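\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}

\title[Abhyankar's conjecture for finite group schemes]{Abhyankar's conjecture on the affine line for finite group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H30 (primary), 14L15, 17B50 (secondary)}
\keywords{fundamental group scheme, Abhyankar's conjecture, $p$-curvature}

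\begin{document}

\begin{abstract}
Over an algebraically closed field of characteristic $p>0$, we show that a finite group scheme is a quotient of Nori's fundamental group scheme of the affine line if and only if it has no nontrivial linearly reductive quotient. For constant groups this is Raynaud's theorem, which we use. For infinitesimal groups it is a conjecture of Otabe, Tonini and Zhang. The proof covers all heights and all characteristics, including $2$ and $3$, and it does not use the classification of simple Lie algebras. Its main step shows that a connected torsor on the affine line lifts along any surjection with infinitesimal kernel after pullback by a separable polynomial.
\end{abstract}

\maketitle

\section*{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\pi^{\mathrm N}(\A^1)$ be Nori's fundamental group scheme \cite{nor} of the affine line over $k$. By a subgroup we mean a closed subgroup scheme. For restricted Lie algebras and groups of height one we refer to \cite{sf} and \cite[II, \S7]{dg}.

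Let $G$ be a finite group scheme over $k$. A $G$-torsor is \emph{saturated} if it has no reduction to a proper subgroup. Thus $G$ is a quotient of $\pi^{\mathrm N}(\A^1)$ exactly when $\A^1$ carries a saturated $G$-torsor. We call $G$ \emph{quasi-$p$} if $G(k)$ is generated by its $p$-subgroups and $\Hom(G,\Gm)=0$. By Nagata's description of linearly reductive groups, this means that $G$ has no nontrivial linearly reductive quotient. Our main result is the following.

\begin{thm}[See also Theorem \ref{4.3}]\label{0.1}
A finite group scheme over $k$ is a quotient of $\pi^{\mathrm N}(\A^1)$ if and only if it is quasi-$p$.
\end{thm}

For constant groups this was conjectured by Abhyankar \cite{abh} and proved by Raynaud \cite{ray}, after Serre \cite{ser} had treated solvable kernels. Otabe \cite[Question 3.3]{ot1} proposed an analogue for infinitesimal groups. For the affine line it is stated as \cite[Conj. 1.3]{otz}. Otabe proved it for solvable groups \cite{ot2} and for certain Frobenius kernels of semisimple groups \cite{ot1}. Otabe, Tonini and Zhang \cite{otz} proved it for simple groups when $p>5$, by means of the classification of simple Lie algebras. No such classification is available for $p=2,3$. Theorem \ref{0.1} settles the conjecture.

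\begin{cor}
For every $p$, an infinitesimal group scheme of any height is a quotient of $\pi^{\mathrm N}(\A^1)$ if and only if it has no nontrivial character.
\end{cor}

The proof rests on a refinement of the following lifting theorem.

\begin{thm}[See also Theorem \ref{3.6}]
Let $G\to\bar G$ be a surjection of finite group schemes with infinitesimal kernel, and let $\bar P$ be a connected $\bar G$-torsor on $\A^1$. Then there is a polynomial $f$ with $f'\ne0$ such that $f^*\bar P$ is connected and lifts to a $G$-torsor.
\end{thm}

For a kernel of height one, lifts are given by connections with vanishing $p$-curvature. Such a connection exists after pullback by $y\mapsto y^p$, and we deform it along $y^p+\epsilon y$. The difficulty is to keep the order of the pole at infinity bounded. After a Kummer cover, the kernel contains $\mu_p$ near infinity. The weight vectors of this $\mu_p$ give local deformations with arbitrarily large poles, and these absorb the obstructions.

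Several ingredients have precedents. The description of torsors by differential forms is due to Artin and Milne \cite{am} in the commutative case. Deforming a curve after composing it with Frobenius is Mori's idea \cite{mor}. Series of iterated $p$-th powers like ours occur in Winter's work on tori \cite{win}. Lemma \ref{2.1} is an explicit form, for certain unipotent groups, of Tits's maximal split subgroup \cite[App. B]{cgp}. Our treatment of commutative kernels follows the strategy of \cite{ser} and \cite{ot2}.

Section \ref{s1} translates lifting into connections, Section \ref{s2} treats the problem at infinity, and Section \ref{s3} proves the lifting theorem. Section \ref{s4} deals with the component group and proves Theorem \ref{0.1}. In Section \ref{s5} we give examples and show that quasi-$p$ groups occur over every affine curve. Otabe's question also concerns groups with nontrivial characters over other curves, and we do not settle that case.

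\section{Lifts are given by flat connections}\label{s1}
Write $G^0$ for the identity component of $G$ and $\Gamma=G(k)$, so that $G=G^0\rtimes\Gamma$. A saturated torsor is connected. We first record which pullbacks preserve these two properties.

\begin{lem}\label{1.1}
Let $P$ be a connected $G$-torsor on $\A^1=\Spec k[t]$. Let $f:C\to\A^1$ be finite and separable, with $C$ a smooth connected curve.
\begin{enumerate}[(1)]
\item The torsor $f^*P$ is connected if $f(z)=z^n$ with $p\nmid n$, or if $f(z)=z^p+cz$ with $c$ outside a finite subset of $k$, or if $\deg f$ is prime to $|\Gamma|$.
\item If $P$ is saturated and $f^*P$ is connected, then $f^*P$ is saturated.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) it suffices that $C$ and the \'etale Galois cover $P/G^0$ have no nontrivial common subcover. In the first case $f$ is totally ramified over $0$. In the second case different $c\neq 0$ give different Artin--Schreier covers of degree $p$. The third case is clear.

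Suppose that $f^*P$ is connected and reduces to $H$. Then $H(k)=\Gamma$, so $P/H\to\A^1$ is radicial. The reduction is a $k[t]$-algebra map $\OO(P/H)\to\OO(C)$. Its values are integral over $k[t]$, and both separable and purely inseparable over $k(t)$. Hence they lie in $k[t]$, and $P$ reduces to $H$.
\end{proof}

From now until Theorem \ref{3.6}, let $N$ be a normal subgroup of $G$ of height one, with Lie algebra $\mf n$ of dimension $d$. Put $\bar G=G/N$, and let $\bar P$ be a $\bar G$-torsor on $S=\Spec k[t]$. A \emph{lift} over $T\to S$ is a $G$-torsor $P$ on $T$ with an isomorphism $P/N\cong\bar P_T$. Let $S'=\Spec k[s]$ with $s^p=t$.

\begin{lem}\label{1.2}
There are a lift $P'$ over $S'$ and a $G$-invariant derivation $\theta$ of $\OO(P')$ that extends the derivation $1\otimes d/ds$ of $\OO(\bar P)\otimes_{k[t]}k[s]$.
\end{lem}
\begin{proof}
Embed $G$ in $X=\mathrm{GL}_n$, and let $X_1\supset N$ be the Frobenius kernel of $X$. The scheme $Y=(X\times\bar P)/G$ has a left action of $X$ and carries an $X$-equivariant lift, namely $X\times\bar P$. The quotient $X_1\backslash Y$ is a torsor on $S$ under $X/X_1\cong\mathrm{GL}_n$, so it has a section. Let $Z\subset Y$ be the preimage of this section. Locally on $S$ for the flat topology, $Z$ is the $X_1$-scheme $X_1/N$. Therefore $\OO(Z)^p\subset k[t]$, and $g\mapsto(g^p)^{1/p}$ defines an $S$-morphism $\zeta:S'\to Z$. Let $P'$ be the corresponding lift.

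By the Poincar\'e--Birkhoff--Witt theorem, $\OO(X_1/N)$ is a truncated polynomial algebra with tangent space $\Lie(X)/\mf n$. Hence $\Lie(X)\otimes k[s]\to\zeta^*T_{Z/S}$ is surjective. Let $\tau$ be the $S$-automorphism $s\mapsto s+\varepsilon$ of $S'[\varepsilon]$, where $\varepsilon^2=0$. Then $\zeta\circ\tau$ is the translate of $\zeta$ by a point of $X$ that is trivial modulo $\varepsilon$. This gives an isomorphism of lifts $\tau^*P'[\varepsilon]\cong P'[\varepsilon]$ that is the identity modulo $\varepsilon$. Such an isomorphism is a derivation $\theta$ as required.
\end{proof}

Fix $(P',\theta)$, and let $\mf m=P'\times^G\mf n$. This restricted Lie algebra over $k[s]$ consists of the $G$-invariant derivations of $\OO(P')$ that vanish on $\OO(\bar P_{S'})$. Fix a basis $b_1,\dots,b_d$ of $\mf m$. For $\ell=(\ell_i)$ and $x=\sum x_ib_i$ we write $\ell(x)=\sum\ell_ix_i$.

Let $\mc B$ be a $k[s]$-algebra with a $k$-derivation $\partial$ such that $\partial^p=0$. The formula $\theta_{\mc B}(g\otimes\beta)=\theta g\otimes\partial(s)\beta+g\otimes\partial\beta$ defines a derivation of $\OO(P')\otimes_{k[s]}\mc B$. For $A\in\mf m_{\mc B}=\mc B^d$ put
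\[
\psi(A)=(\theta_{\mc B}+A)^p\in\mf m_{\mc B},\qquad\nabla_A=\ad(\theta_{\mc B}+A).
\]
If $\Theta$ is the matrix of $\ad\theta$, which has entries in $k[s]$, then
\begin{equation}\label{nabla}
\nabla_Ax=\partial x+\partial(s)\Theta x+[A,x].
\end{equation}
We call $A$ \emph{flat} if $\psi(A)=0$, and $x$ \emph{horizontal} if $\nabla_Ax=0$. The element $\psi(A)$ is horizontal, and $\nabla_A^p=\ad\psi(A)$. Horizontal elements are stable under the bracket and the $p$-map. If the elements $\nabla_A^iB$ commute with each other, Jacobson's formula gives
\begin{equation}\label{jac}
\psi(A+B)=\psi(A)+\nabla_A^{p-1}B+B^{[p]}.
\end{equation}

Let $\phi\in k[y]$ with $\phi'\neq0$, and define $f\in k[z]$ by $f(y^p)=\phi(y)^p$. Take $\mc B=k[y]$ with $s=\phi$ and $\partial=d/dy$. By Cartier descent \cite[Thm. 5.1]{kat}, a flat $A\in k[y]^d$ descends $\phi^*P'$ to a lift $P_A$ of $f^*\bar P$ over $\Spec k[z]$, where $z=y^p$.

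We call a subgroup $H$ a \emph{supplement} if $HN=G$. If $f^*\bar P$ is saturated, then $P_A$ can reduce only to supplements. We say that $A\in k[y]^d$ is \emph{$D$-independent} if $\deg\ell(A)>D$ for every nonzero $\ell\in k[y]^d$ of degree at most $D$. This is the injectivity of a linear map whose matrix consists of coefficients of $A$. The next lemma is our test for saturation.

\begin{lem}\label{1.3}
There is an integer $D$ such that the following holds for all $\phi$ as above of degree at most $p$.
\begin{enumerate}[(1)]
\item If $A$ is flat and $D$-independent, then $P_A$ does not reduce to a proper supplement.
\item If $H$ is a supplement with $H\cap N=1$, then $P_A$ reduces to $H$ for at most one flat $A$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $P_A$ reduces to a supplement $H$. The reduction gives a $k[s]$-algebra map $\xi:\OO(P')^H\to k[y]$ such that
\begin{equation}\label{hor}
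\sum_iA_i\,\xi(b_ig)=\partial\xi(g)-\phi'\xi(\theta g)\qquad(g\in\OO(P')^H).
\end{equation}
Since $P'/H\to S'$ is radicial, $\xi$ does not depend on $A$. Over the algebraic closure of $k(y)$, the linear map $x\mapsto(g\mapsto\xi(xg))$ on $\mf m$ becomes the tangent map $\mf n\to T_1(G/H)$, whose kernel is $\Lie(H\cap N)$. This proves (2).

Now let $H\neq G$, so that $\Lie(H\cap N)\neq\mf n$. Measure degrees in $\OO(P')$ by a fixed $k[s]$-basis. The module $\OO(P')^H$ is the kernel of a map $\OO(P')\to\OO(P')\otimes\OO(H)$ whose matrix has degree bounded independently of $H$. By Cramer's rule it is spanned, over $k(s)$, by elements of bounded degree. For one of these elements $g$, the vector $\ell=(\xi(b_ig))_i$ is nonzero. Each value $\xi(g')$ is a root of the characteristic polynomial of multiplication by $g'$, so its degree is bounded in terms of the degree of $g'$. Hence $\ell$ and the right side of (\ref{hor}) have degree at most a constant $D$, independent of $H$, $\phi$ and $A$. This proves (1).
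\end{proof}

\section{Flat connections at infinity}\label{s2}
A \emph{torus} is a commutative restricted Lie algebra whose $p$-map is injective after every field extension. An element $h$ is \emph{toral} if $h^{[p]}=h$. Over a separably closed field, the toral elements of a torus form an $\F_p$-structure on it.

Let $F'$ be a field of characteristic $p$ that has degree $p$ over $F=F'^p$. Write $F'=F(y)$ and $\partial=d/dy$. For a finite-dimensional commutative restricted Lie algebra $\mf c$ over $F$, define two maps $\mf c\otimes F'\to\mf c$ by
\[
\pr=-1\otimes\partial^{p-1},\qquad\rho(B)=B^{[p]}.
\]
The first is $F$-linear and satisfies $\pr(y^{p-1}c)=c$ for $c\in\mf c$. The second is semilinear for the Frobenius isomorphism $F'\to F$.

\begin{lem}\label{2.1}
There are a restricted subalgebra $U\subset\mf c$ and an $F$-linear map $\sigma:U\to U\otimes F'$ such that $\mf c/U$ is a torus, $\pr\circ\,\sigma=\mathrm{id}$, and $\rho\circ\sigma$ is nilpotent. In particular $\pr-\rho$ maps $U\otimes F'$ onto $U$.
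\end{lem}
\begin{proof}
Put $U_0=0$ and $U_{i+1}=\pr(\rho^{-1}U_i)$. These $F$-subspaces increase to a subspace $U$ with $U=\pr(\rho^{-1}U)$. Every $F'$-subspace $V$ lies in $\pr(V)\otimes F'$, because $B=\sum_{i<p}y^i\pr(y^{p-1-i}B)$. So $\rho^{-1}U\subset U\otimes F'$. On the other hand $\dim_{F'}\rho^{-1}U\geq\dim_FU$, since $\rho$ is a semilinear map between spaces of equal dimension. Thus $\rho^{-1}U=U\otimes F'$. This says that $U$ is restricted and that $\mf c/U$ is a torus.

Using a basis adapted to the $U_i$, choose a section $\sigma$ of $\pr$ with $\sigma(U_{i+1})\subset\rho^{-1}U_i$. Then $\rho\sigma$ is nilpotent, and $\pr-\rho$ sends $\sum_{i\geq0}\sigma(\rho\sigma)^ic$ to $c$.
\end{proof}

The next lemma is where Kummer covers enter.

\begin{lem}\label{2.2}
Assume that $\mf n\ne0$ has trivial center. After replacing $(\bar P,P',\theta)$ by its pullback along $t\mapsto t^n$, $s\mapsto s^n$ for some $n$ prime to $p$, there are a flat $A_\infty\in k((1/s))^d$ and elements $h_\infty,v_\infty\in k((1/s))^d$, horizontal for $A_\infty$, such that
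\[
h_\infty^{[p]}=h_\infty,\qquad[h_\infty,v_\infty]=v_\infty\neq0.
\]
\end{lem}
\begin{proof}
It suffices to find these elements over $F'=\bigcup_{p\nmid n}k((s^{-1/n}))$, with $\partial=d/ds$. The absolute Galois group of $F=F'^p$ is a pro-$p$ group. Hence every nonzero torus over $F$ contains a nonzero toral element.

We claim that $\pr-\rho$ is surjective for every $\mf c$ over $F$. By Lemma \ref{2.1} and d\'evissage we may assume that $\mf c$ is spanned by a toral element. The claim is then the surjectivity of $1-\mc C$ on $k((\varpi))\,d\varpi$, where $\mc C$ is the Cartier operator. Write a form as $g\,d\varpi/\varpi$. If $g\in\varpi^{-1}k[\varpi^{-1}]$, then $\mc C$ is nilpotent on it. If $g$ is constant, we use that $k$ is algebraically closed. If $g\in\varpi k[[\varpi]]$, then $-\sum_{i\geq1}g^{p^i}d\varpi/\varpi$ is a preimage. This proves the claim.

Let $\mf c$ be the $F$-span of the horizontal elements $\psi(0)^{[p]^i}$, $i\geq0$. By (\ref{jac}), a solution $A_\infty\in\mf c\otimes F'$ of $(\pr-\rho)A_\infty=\psi(0)$ is flat. The horizontal elements for $A_\infty$ form an $F$-structure $\mf g$ on $\mf m_{F'}$. As $\mf g$ has trivial center, Engel's theorem gives an element that is not $p$-nilpotent. Its high $p$-th powers span a nonzero torus, which contains a toral element $h\ne0$. The operator $\ad h$ is nonzero and diagonalizable over $\F_p$. So a multiple $h_\infty\in\F_ph$ has the eigenvalue $1$, and we take an eigenvector $v_\infty$.
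\end{proof}

We will need the pair $(h_\infty,v_\infty)$ to be as transcendental as possible. For this we use the following elementary fact.

\begin{lem}\label{2.3}
Let $\Omega$ be a nonempty complete metric space, and let $E$ be a $k$-vector space of countable dimension of continuous functions $\Omega\to k((\varpi))$. Assume that no nonzero element of $E$ vanishes on a nonempty open set. Then there is a point at which no nonzero element of $E$ vanishes.
\end{lem}
\begin{proof}
By Baire's theorem it suffices to show, for $E$ of finite dimension, that such points form a dense open set. Let $E_x\subset E$ consist of the functions vanishing at $x$. For $m$ large, $E_x=\{g:g(x)\in\varpi^mk[[\varpi]]\}$. Hence $E_{x'}\subset E_x$ for all $x'$ near $x$, which gives openness. If $x$ minimizes $\dim E_x$ in a given open set, then $E_{x'}=E_x$ near $x$, so $E_x=0$.
\end{proof}

Let $\mc W$ be the $k(s)$-scheme of pairs $(h,v)$ in $\mf m_{k(s)}$ with $h^{[p]}=h$ and $[h,v]=v$. It is smooth. Indeed, if $h$ is toral modulo a square-zero ideal, then $h^{[p]}$ is a toral lift. The element $v$ then lifts by means of the projector $1-(\ad h-1)^{p-1}$.

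\begin{lem}\label{2.4}
Assume moreover that $\bar P$ is connected and that $N$ is a minimal normal subgroup of $G$. Then the pair in Lemma \ref{2.2} can be chosen so that the following holds.
\begin{enumerate}[(1)]
\item The point $(h_\infty,v_\infty)$ lies over the generic point of a component of $\mc W$.
\item The only restricted ideal $\mf f\subset\mf m_{k(s)}$ with $v_\infty\in\mf f\otimes k((1/s))$ is $\mf m_{k(s)}$.
\end{enumerate}
\end{lem}
\begin{proof}
The horizontal pairs are the rational points of a smooth $k((1/t))$-structure on $\mc W\otimes k((1/s))$. Let $\Omega$ be the set of rational points of the component through the given pair. By the implicit function theorem, every nonempty open subset of $\Omega$ is geometrically Zariski dense in this component. After base change, the component dominates a component $\mc W_1$ of $\mc W$, on which $v$ is not identically zero. We get (1) by applying Lemma \ref{2.3} to the polynomial functions of $(h,v)$ with coefficients in $k[s]$.

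Let $\mc V\subset\mf n\times\mf n$ be the $k$-scheme defined by the same equations. The scheme $\mc W$ is the twist of $\mc V$ by $P'_{k(s)}$, which is connected. Hence $\mc W_1$ is the twist of a $G$-stable union $\mc V_1$ of components of $\mc V$. The linear span of the values of $v$ on $\mc V_1$ is nonzero and $G$-stable. The restricted ideal it generates is therefore the Lie algebra of a nontrivial normal subgroup of $G$, so it equals $\mf n$. By (1), an ideal $\mf f$ as in (2) contains all values of $v$ on $\mc W_1$. Trivializing $P'$ over the algebraic closure of $k(s)$, we obtain (2).
\end{proof}

\section{The lifting theorem}\label{s3}
A minimal normal subgroup of $G$ contained in $G^0$ equals its Frobenius kernel, so it has height one. In this section $N$ is such a subgroup and $\bar P$ is connected. The center of $\mf n$ is a $G$-stable restricted subalgebra. If $\mf n$ is commutative, so is the image of the $p$-map. Hence there are three cases: $\mf n$ is commutative with zero $p$-map, $\mf n$ is a torus, or $\mf n$ has trivial center.

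\subsection{The case of commutative kernels}
Let $V\to\A^1$ be an \'etale $\Gamma$-torsor and $M$ a finite $\F_p[\Gamma]$-module. The Cartier operator $\mc C$ acts on
\[
\mc E_M(V)=\bigl(M\otimes_{\F_p}H^0(V,\Omega^1_V)\bigr)^\Gamma.
\]
Bounding the poles at infinity writes this space as a union of finite-dimensional $\mc C$-stable subspaces. Hence $1-\mc C$ is surjective on it. Moreover it is spanned by the forms that are fixed by $\mc C$ and the forms that are killed by a power of $\mc C$. Let $c_M(V)$ be the $\F_p$-dimension of the space of fixed forms. This number does not decrease under pullback by a separable polynomial.

\begin{prop}\label{3.1}
Assume that $\mf n$ is commutative, and take $\phi=y$.
\begin{enumerate}[(1)]
\item If the $p$-map of $\mf n$ is zero, then for every $D$ there is a flat $D$-independent $A\in k[y]^d$.
\item If $\mf n$ is a torus and $M$ is its $\F_p[\Gamma]$-module of toral elements, then the number of flat $A\in k[y]^d$ is $p^{c_M(V)}$, where $V=\bar P/\bar G^0$.
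\end{enumerate}
\end{prop}
\begin{proof}
We have $\nabla_0^p=\ad\psi(0)=0$, so $\mf m$ has a horizontal basis $c_1,\dots,c_d$. In case (1), the element $A=y^{p-1}\psi(0)+\sum y^{pn_i}c_i$ is flat by (\ref{jac}). It is $D$-independent for $0\ll n_1\ll\dots\ll n_d$.

In case (2), $G^0$ acts trivially on $N$. So $A\mapsto A\,ds$ identifies $\mf m$ with $\mc E_M(V_{S'})$, and (\ref{jac}) reads
\[
\psi(A)=\psi(0)+\bigl((1-\mc C)A\bigr)^{[p]}.
\]
The $p$-map is a bijection from $\mf m$ onto its horizontal elements. Hence the flat elements form a coset of $\ker(1-\mc C)$. Finally, Frobenius identifies $V_{S'}$ with $V$ as a scheme with $\Gamma$-action.
\end{proof}

\subsection{The case of kernels with trivial center}
Now let $\mf n$ have trivial center. We make the pullback of Lemma \ref{2.2}, which keeps $\bar P$ connected, and fix $A_\infty,h_\infty,v_\infty$ as in Lemma \ref{2.4}. Our goal is the following statement.

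\begin{prop}\label{3.2}
For every $D$ there are infinitely many $\epsilon\in k$ such that a flat $D$-independent $A\in k[y]^d$ exists for $\phi=y^p+\epsilon y$.
\end{prop}

For a $k[\eta]$-algebra $R$, we make $R((1/y))$ a $k((1/s))$-algebra by
\[
s=y^p+\eta^2y,
\]
and we put $\partial=d/dy$. The degree of a series or of a vector is the largest exponent of $y$ that occurs. Congruences are understood coefficientwise. By the chain rule, $\eta^2A_\infty$ is flat, and $h_\infty,v_\infty$ are horizontal for it. Since $\partial s=\eta^2$, we have
\begin{equation}\label{lin}
\psi(A)=\partial^{p-1}A+\Psi(A).
\end{equation}
Here $\Psi$ is a polynomial over $k[\eta,y]$ in the coordinates of $A$ and their derivatives. Its constant and linear terms are divisible by $\eta^2$.

There is a constant $c$ with $\deg x^{[p]}\leq p\deg x+c$ for all $x$. So if $\deg\psi(A)$ is below a certain bound, independent of $R$, then
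\begin{equation}\label{ret}
r(A)=A+\sum_{i\geq0}y^{p^{i+1}-1}\psi(A)^{[p]^i}
\end{equation}
converges, and $\deg(r(A)-A)\leq\deg\psi(A)+p-1$. By (\ref{jac}), $r(A)$ is flat.

Let $(e_j)_{j\in J}$ be the family of monomials $y^{-n}b_i$ with $n\geq1$ and $n\not\equiv1\pmod p$. They are killed by $\partial^{p-1}$. Let $J_n$ be the finite set of $j$ with $\deg e_j>-n$. Fix a large integer $n_0$, and put
\[
\mc A=k[a_j:j\notin J_{n_0}],\qquad\delta=\sum_{j\notin J_{n_0}}a_je_j,\qquad A_1=r(\eta^2A_\infty+\eta\delta),
\]
where the $a_j$ are indeterminates. Thus $A_1\in\mc A[\eta]((1/y))^d$ is flat, and $A_1\equiv\eta\delta\pmod{\eta^2}$ by (\ref{lin}).

The pair $(h_\infty,v_\infty)$ deforms along $A_1$ as follows. The operator
\[
\Pi(x)=-\nabla_{A_1}^{p-1}(y^{p-1}x)
\]
is a projector onto the horizontal elements for $A_1$. Put $h_1=\Pi(h_\infty)$. The difference $h_1-h_\infty$ is divisible by $\eta$, and its degree tends to $-\infty$ with $n_0$. So for $n_0$ large we can define
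\[
h=h_1+\sum_{i\geq0}(h_1^{[p]}-h_1)^{[p]^i},\qquad v=\bigl(1-(\ad h-1)^{p-1}\bigr)\Pi(v_\infty).
\]
Then $(h,v)$ is a point of $\mc W$ that is horizontal for $A_1$ and congruent to $(h_\infty,v_\infty)$ modulo $\eta$.

We now pass to the generic point of this family. Let
\[
\mc S=\bigcup_{q}\mc A^{1/q}[\eta^{1/q}]((1/y)),
\]
where $q$ runs over the powers of $p$, and let $F'$ be its fraction field. The kernel of $\partial$ on $F'$ is $F=F'^p$, and $F'=F(y)$. Let $\val$ be the $\eta$-adic valuation of $F'$, with $\val(\eta)=1$. It is extended to vectors by taking the minimum over the coordinates. The residue field is the fraction field of $\bigcup_q\mc A^{1/q}((1/y))$.

Let $\mf c$ be the $F$-span of the horizontal elements $v^{[p]^i}$, $i\geq0$. Then $\mf c\otimes F'$ embeds in $\mf m_{F'}$. Let $U\subset\mf c$ and $\sigma$ be as in Lemma \ref{2.1}. The next lemma says that $U$ points in a totally irrational direction.

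\begin{lem}\label{3.3}
There is $\tilde u\in U$ with $\val(\tilde u)=0$ whose reduction $u$ lies in $k((y^{-p}))^d$ and has coordinates that are linearly independent over $k(y)$.
\end{lem}
\begin{proof}
Let $L\subset F'$ be the field of elements algebraic over the field generated by $k(s)$ and the coordinates of $(h,v)$. By Lemma \ref{2.4} (1), the map $\OO(\mc W)\to\mc S$ followed by reduction has a minimal prime as kernel. So the map $\OO(\mc W)\to\mc S$ has the same kernel, and $\val$ is trivial on $L$. The reductions of the elements of $L$ are algebraic over $k((1/y))$. They lie in $k((1/y))$, because this field is algebraically closed in $k_1((1/y))$ for every extension $k_1$ of $k$.

Over an algebraically closed field, a commutative restricted Lie algebra is the sum of its $p$-nilpotent part and a torus. A restricted subalgebra with toral quotient is spanned by the nilpotent part and some of the finitely many toral elements. Hence $U\otimes F'$ is defined over $L$. Let $u_1,\dots,u_m\in L^d$ be its reduced echelon basis. Let $\mf f$ be the smallest $k(s)$-subspace of $\mf m_{k(s)}$ with $U\subset\mf f\otimes F'$. We show in three steps that $\mf f=\mf m_{k(s)}$.

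First, $\mf f$ is an ideal. Let $\ell\in k(s)^d$ vanish on $\mf f$, and let $x$ be one of the $u_i$. Then $\ell(x)=0$ and $\ell(\nabla_{A_1}x)=0$. Differentiating the first equation and using (\ref{nabla}), we get
\[
\ell([A_1,x])=\eta^2\bigl((d\ell/ds)(x)-\ell(\Theta x)\bigr).
\]
Divide by $\eta$ and reduce. This gives a linear relation between the coordinates of $\delta$, whose coefficients are the reductions of the elements $\ell([b_i,x])\in L$. The coordinates of $\delta$ are linearly independent over $k((1/y))$. Thus $\ell([b_i,x])=0$ for all $i$. So $\ell\circ\ad b_i$ vanishes on $U$, and hence on $\mf f$.

Second, $\mf f$ is restricted. The $p$-map induces a semilinear map $\mf f\to\mf m_{k(s)}/\mf f$. Since $\partial s\neq0$, the extension $F'/k(s)$ is separable. So the kernel of this map commutes with the extension to $F'$. The extended kernel contains $U$, and by minimality the kernel is $\mf f$.

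Third, $\mf c/U$ is a torus, so $v\in U+\sum_{i\geq1}Fv^{[p]^i}$. The elements $v^{[p]^i}$ with $i\geq 1$ commute with $h$. Therefore $v=[h,v]\in[h,U]\subset\mf f\otimes F'$. Reducing modulo $\eta$ and applying Lemma \ref{2.4} (2), we find $\mf f=\mf m_{k(s)}$.

Let $\bar u_i\in k((1/y))^d$ be the reduction of $u_i$. The vector $\nabla_{A_1}u_i$ lies in $U\otimes F'$ and reduces to $\partial\bar u_i$. Hence $\partial\bar u_i$ lies in the span of the $\bar u_l$. Its pivot entries vanish, so it is zero, and $\bar u_i\in k((y^{-p}))^d$. Reduction is injective on $L$ and sends $s$ to $y^p$. So no nonzero $\ell\in k[y^p]^d$ vanishes on all the $\bar u_i$.

By Lemma \ref{2.3} there is $u=\sum\kappa_i\bar u_i$, with $\kappa_i\in k((y^{-p}))$, whose coordinates are linearly independent over $k(y^p)$. They are then independent over $k(y)$. We take $\tilde u=\Pi(\sum\kappa_iu_i)$.
\end{proof}

Next we move $A_1$ in the direction $u$ while keeping it flat. The point is that the formula is a finite sum.

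\begin{lem}\label{3.4}
There are $\Delta\in\mc S^p$ with $\val(\Delta)=0$, and finitely many vectors $B_{i,l}\in\mf m_{\mc S}$, for $0\leq i\leq p-2$ and $l\geq0$, with the following properties.
\begin{enumerate}[(1)]
\item We have $B_{i,0}=\eta\Delta y^i\tilde u$, and $B_{i,l}$ is divisible by $\eta^2$ for $l\geq1$.
\item Put $B(\mu)=\sum_{i,l}\mu_i^{p^l}B_{i,l}$ for $\mu=\sum_{i\leq p-2}\mu_iy^i$. Then $\psi(A_1+B(\mu))=0$ identically in indeterminates $\mu_i$ with $\partial\mu_i=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $c$ with $\val(\sigma x)\geq\val(x)-c$ for $x\in U$, and choose $n\geq1$ with $p^n\geq c$. Fix $i$, and define elements of $U\otimes F'$ by
\[
B_0=\eta y^i\tilde u,\qquad
B_{l+1}=\begin{cases}y^{p-1}\rho(B_l)&\text{if }l<n,\\ \sigma\rho(B_l)&\text{if }l\geq n.\end{cases}
\]
Then $\pr B_0=0$ and $\pr B_{l+1}=\rho B_l$. Also $B_l=0$ for $l$ large, as $\rho\sigma$ is nilpotent. Since $\val(\rho x)\geq p\val(x)$, we get $\val(B_l)\geq p^{\min(l,n)}$ by induction.

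For $\mu_i\in F$, the sum $\sum_l\mu_i^{p^l}B_l$ is killed by $\pr-\rho$. By (\ref{jac}), adding such sums to $A_1$ preserves flatness. This is a polynomial identity in the $\mu_i$, because $F$ is infinite. Finally, choose $\Delta\in\mc S^p$ of valuation zero that clears the denominators of all the $B_l$, for all $i$. Put $B_{i,l}=\Delta^{p^l}B_l$.
\end{proof}

Let $\mc K$ be the kernel of $\partial^{p-1}$ on $k((1/y))$. It consists of the sums $\sum_{i\leq p-2}\nu_iy^i$ with $\nu_i\in k((y^{-p}))$. We need the following version of Kronecker's approximation theorem.

\begin{lem}\label{3.5}
For every $n$, the map $\mc K\to k^{J_n}$ that sends $\nu$ to the coefficients of $\nu u$ at the $e_j$ is surjective.
\end{lem}
\begin{proof}
A nonzero linear form on $k^{J_n}$ takes $x$ to the coefficient of $y^{-1}$ in $\ell(x)$, for a nonzero $\ell\in k[y]^d$ in which no exponent is divisible by $p$. Then $\ell(u)\neq0$, and no exponent in $\ell(u)$ is divisible by $p$. If $y^m$ occurs in $\ell(u)$, then $\nu=y^{-1-m}$ lies in $\mc K$, and the form does not vanish on $\nu u$.
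\end{proof}

We can now produce a polynomial solution.

\begin{proof}[Proof of Proposition \ref{3.2}]
Choose $q$ such that $\Delta$ and the $B_{i,l}$ have coefficients in $\mc A^{1/q}[\eta^{1/q}]$. Let $\bar\Delta\in\mc A^{1/q}((y^{-p}))$ be the reduction of $\Delta$.

\emph{Step 1: the leading term.} The leading coefficient of $\bar\Delta$ involves only the $a_j$ with $j\in J_{n_1}$, for some $n_1\geq n_0$. Choose $\alpha_j\in k$ for $j\in J_{n_1}$, with $\alpha_j=0$ on $J_{n_0}$, such that this coefficient does not vanish at $(\alpha_j)$. By Lemma \ref{3.5} there is $\nu_0\in\mc K$ such that $\nu_0u$ has coefficient $-\alpha_j$ at $e_j$ for all $j\in J_{n_1}$. We use the same rule to define $\alpha_j$ for the remaining $j$.

These are finitely many linear conditions on $\nu_0$, so we may take $\deg\nu_0$ arbitrarily large. For nonzero $\ell\in k[y]^d$ of degree at most $D$, the degree of $\ell(u)$ is bounded below, since $\ell\mapsto\ell(u)$ is injective on a finite-dimensional space. Hence we may assume that the polynomial part $A_0$ of $\nu_0u$ is $D$-independent.

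For $j\in J_{n_0}$, choose $\nu_j\in\mc K$ such that $\nu_ju$ has coefficient $1$ at $e_j$ and coefficient $0$ at the other $e_i$ with $i\in J_{n_0}$.

\emph{Step 2: a family of local solutions.} Let $n_2\geq n_1$, and put
\[
R=k[[\eta^{1/q},\,x_j^{1/q}:j\in J_{n_2}]],\qquad\nu=\nu_0+\sum_{j\in J_{n_0}}x_j\nu_j.
\]
Map $\mc A^{1/q}[\eta^{1/q}]$ to $R$ by sending $a_j$ to $\alpha_j+x_j$ if $j\in J_{n_2}$, and to $0$ otherwise. Then $\bar\Delta$ becomes invertible in $R((y^{-p}))$. By Lemma \ref{3.4}, the element $A_2=A_1+B(\nu/\bar\Delta)$ of $R((1/y))^d$ is flat, and
\begin{equation}\label{lead}
A_2\equiv\eta(\delta+\nu u)\pmod{\eta^{1+1/q}}.
\end{equation}
The degree of $A_2$ has a bound independent of $n_2$. So we can fix $n_2$ so large that $r(A_2+\tau)$ is defined for all $\tau$ of degree at most $-n_2$.

\emph{Step 3: the tail.} Let $T$ be the module of sums $\sum_{j\notin J_{n_2}}c_je_j$ with $c_j\in\eta R$. It is $\eta$-adically complete and is killed by $\partial^{p-1}$. For $\tau\in T$ write $r(A_2+\tau)=A_2+\tau+\gamma(\tau)$. By (\ref{lin}) and (\ref{ret}), $\gamma(\tau)$ is divisible by $\eta^2$. For the same reason, $\tau\equiv\tau'\pmod{\eta^m}$ implies $\gamma(\tau)\equiv\gamma(\tau')\pmod{\eta^{m+1}}$. So the map sending $\tau$ to the $T$-component of $-A_2-\gamma(\tau)$ is a contraction. Let $\tau$ be its fixed point. Then $A_3=r(A_2+\tau)$ is flat, and its coefficient at $e_j$ is zero for every $j\notin J_{n_2}$.

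\emph{Step 4: the remaining equations.} For $j\in J_{n_2}$, write the coefficient of $A_3$ at $e_j$ as $\eta g_j$. We use (\ref{lead}) to compute $g_j$ modulo $\eta^{1/q}$. For $j\in J_{n_0}$ it is $x_j$. For the other $j$ it is $x_j$ plus a linear form in the $x_i$ with $i\in J_{n_0}$. Therefore $R/(g_j)$ becomes artinian modulo $\eta$. It has dimension at least one by Krull's theorem. So some prime $\mf p$ of $R$ contains all the $g_j$ and does not contain $\eta$.

We now work over the noetherian local domain $R_1=R/\mf p$. Write $A_3=A+E$, where $A$ is the polynomial part. Only monomials $y^{-n}b_i$ with $n\equiv1\pmod p$ occur in $E$. Let $I\subset R_1$ be the ideal generated by the coefficients of $E$. Since $A$ and $E$ are divisible by $\eta$, (\ref{lin}) gives
\[
0=\psi(A+E)\equiv\psi(A)+\partial^{p-1}E\pmod{\eta I}.
\]
Here $\psi(A)$ is a polynomial. The series $\partial^{p-1}E$ involves only negative powers of $y$, and up to sign it has the same coefficients as $E$. Thus $I\subset\eta I$, and $I=0$ by Nakayama's lemma. Hence $A\in R_1[y]^d$ is flat.

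\emph{Step 5: specialization.} The vector $A/\eta$ reduces to $A_0$ modulo the maximal ideal of $R_1$. So one of the minors that express $D$-independence is nonzero for $A$. The element $\eta^2$ is nonzero and lies in the maximal ideal, so it is transcendental over $k$. Consider the $k$-subalgebra of the fraction field of $R_1$ generated by $\eta$, the coefficients of $A$ and the inverse of this minor. It is of finite type, and $\eta^2$ takes infinitely many values $\epsilon$ at its $k$-points. Each such point gives a solution.
\end{proof}

Propositions \ref{3.1} and \ref{3.2} together give the lifting theorem.

\begin{thm}\label{3.6}
Let $G\to\bar G$ be a surjection of finite group schemes with infinitesimal kernel, and let $\bar P$ be a connected $\bar G$-torsor on $\A^1$. Then there is a polynomial $f$ with $f'\ne0$ such that $f^*\bar P$ is connected and lifts to a $G$-torsor.
\end{thm}
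\begin{proof}
By induction on the order of the kernel, we may assume that it is a minimal normal subgroup $N$. If $\mf n$ is commutative, then $\bar P$ lifts by Proposition \ref{3.1}. Otherwise Proposition \ref{3.2} gives a lift after pullback by $z^n$ and then by $z^p+\epsilon^pz$, for infinitely many $\epsilon$. By Lemma \ref{1.1} (1), almost all of these pullbacks are connected.
\end{proof}

\section{Every quasi-$p$ group scheme occurs}\label{s4}
When the kernel is of multiplicative type, Proposition \ref{3.1} gives only finitely many lifts. To get a saturated one we need a $\Gamma$-cover with large invariants $c_M$. We obtain it from two results of Raynaud \cite{ray}. The second is \cite[Thm. 2.2.3]{ray}, also restated in \cite[Thm. 3.5]{dk}.

\begin{thm}[Raynaud]\label{4.1}\leavevmode
\begin{enumerate}[(1)]
\item Every finite quasi-$p$ group is the Galois group of a connected \'etale cover of $\A^1$.
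\item Let $Q$ be a $p$-subgroup of a finite group $\Lambda$, and let $\Lambda_i$ be subgroups that generate $\Lambda$. Assume that each $\Lambda_i$ is the Galois group of a connected \'etale cover of $\A^1$ with an inertia group at infinity contained in $Q$. Then there is a connected \'etale $\Lambda$-cover of $\A^1$ with inertia group $Q$ at infinity.
\end{enumerate}
\end{thm}

\begin{lem}\label{4.2}
Let $\Gamma$ be a finite quasi-$p$ group and $n\geq1$. There is a connected \'etale $\Gamma$-cover $V\to\A^1$ such that $c_M(V)\geq n$ for every nontrivial simple $\F_p[\Gamma]$-module $M$.
\end{lem}
\begin{proof}
By Theorem \ref{4.1} (1), Abhyankar's lemma and Lemma \ref{1.1} (1), there is a connected $\Gamma$-cover whose inertia group $Q$ is a $p$-group. Let $E$ be the direct sum of $n$ copies of each nontrivial simple module, and let $\Lambda=E\rtimes\Gamma$. Each simple summand contains a nonzero vector $m$ fixed by $Q$. The subgroup $m\Gamma m^{-1}$ contains $Q$. Together with $\Gamma$ it generates a subgroup containing that summand, because $m$ is not fixed by $\Gamma$. By Theorem \ref{4.1} (2) there is a connected $\Lambda$-cover $W$ with inertia group $Q\subset\Gamma$. Put $V=W/E$.

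Fix $M$, and view its dual $M^\vee$ as a local system on $\A^1$ by means of $V$. The $n$ projections $E\to M^\vee$ give classes in $H^1(\A^1,M^\vee)$. They are linearly independent, since $W$ is connected. They vanish over $k((1/t))$, since $Q\subset\Gamma$.

Let $\mc F=(M^\vee\otimes\OO(V))^\Gamma$, with its Frobenius $\varphi$, and let $\mc F_\infty=\mc F\otimes k((1/t))$. Then $H^1(\A^1,M^\vee)=\mc F/(\varphi-1)\mc F$. A class that vanishes at infinity is represented by $(\varphi-1)x$ with $x\in\mc F_\infty$. So the space $\mc X$ of $\varphi$-fixed elements of $\mc F_\infty/\mc F$ has $\F_p$-dimension at least $n$.

The residue pairing embeds $\mc F_\infty/\mc F$ in the dual of $\mc E_M(V)$. For $x\in\mc X$, the corresponding linear form $\lambda$ satisfies $\lambda(\mc C\omega)^p=\lambda(\omega)$. It therefore vanishes on the forms killed by a power of $\mc C$, and takes values in $\F_p$ on the fixed forms. These two kinds of forms span $\mc E_M(V)$. Hence $\dim\mc X\leq c_M(V)$.
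\end{proof}

We now have everything needed for the main theorem.

\begin{thm}\label{4.3}
A finite group scheme $G$ over $k$ is a quotient of $\pi^{\mathrm N}(\A^1)$ if and only if it is quasi-$p$.
\end{thm}
\begin{proof}
On $\A^1$, all torsors under $\mu_m$ and under constant groups of order prime to $p$ are trivial. So the condition is necessary.

Let $G$ be quasi-$p$, and let $n\geq1$. We show by induction on the order of $G^0$ that there is a saturated $G$-torsor $P$ with $c_M(P/G^0)\geq n$ for all nontrivial simple $\F_p[\Gamma]$-modules $M$. If $G^0=1$, this is Lemma \ref{4.2}.

Otherwise let $N\subset G^0$ be a minimal normal subgroup of $G$. Enlarge $n$ so that $p^n>|G|^d$, where $d=\dim\mf n$. The group $\bar G=G/N$ is quasi-$p$, so it has a torsor $\bar P$ with the required properties. By Lemma \ref{1.1} (2), these properties survive every pullback by a separable polynomial that keeps $\bar P$ connected. It remains to find a lift of such a pullback that does not reduce to a proper supplement.

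If $\mf n$ is commutative with zero $p$-map, we apply Proposition \ref{3.1} (1) and Lemma \ref{1.3} (1).

If $\mf n$ has trivial center, we first make the pullback of Lemma \ref{2.2}. We then take $D$ as in Lemma \ref{1.3}. Proposition \ref{3.2} and Lemma \ref{1.1} (1) give a flat $D$-independent $A$ for which the pullback of $\bar P$ is connected. By Lemma \ref{1.3} (1), $P_A$ is saturated.

Finally let $\mf n$ be a torus. Its module $M$ of toral elements is simple. A lift exists by Proposition \ref{3.1} (2), so we may assume that there is a proper supplement $H$. For any such $H$, the group $H\cap N$ is normalized by $H$ and by $N$, and hence is trivial. Thus $G=N\rtimes H$. The module $M$ is nontrivial, since otherwise $G\cong\mu_p\times H$ would have a nontrivial character.

The proper supplements are the graphs of the crossed homomorphisms $H\to N$. Such a map is trivial on the reduced subgroup $H(k)$. So it is determined by its restriction to $H^0$, which is a homomorphism $H^0\to N\cong\mu_p^d$. Distinct characters are linearly independent, so there are at most $|G|^d$ proper supplements. By Proposition \ref{3.1} (2) there are at least $p^n>|G|^d$ flat elements $A$. By Lemma \ref{1.3} (2), one of the torsors $P_A$ is saturated.
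\end{proof}

\section{Examples}\label{s5}
\subsection{Simple groups and semidirect products}
A noncommutative simple infinitesimal group scheme has no nontrivial character. By Theorem \ref{4.3} it is a quotient of $\pi^{\mathrm N}(\A^1)$. This covers the simple groups in characteristics $2$, $3$ and $5$ that were left open in \cite{otz}. The same holds for every perfect infinitesimal group scheme.

For a group that is neither constant nor connected, take a finite quasi-$p$ group $\Gamma$ and a finite $\F_p[\Gamma]$-module $M$. Theorem \ref{4.3} shows that $(\mu_p\otimes M)\rtimes\Gamma$ is a quotient of $\pi^{\mathrm N}(\A^1)$ exactly when the module of coinvariants $M_\Gamma$ is zero.

\subsection{Other affine curves}
The theorem also gives torsors on arbitrary affine curves.

\begin{prop}
Let $C$ be a smooth connected affine curve over $k$. Every quasi-$p$ finite group scheme $G$ is a quotient of $\pi^{\mathrm N}(C)$.
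\end{prop}
\begin{proof}
Let $l$ be a sufficiently large prime. By the Riemann--Roch theorem there is a function on $C$ with poles at all the points at infinity, and with polar divisor of degree $l$. It defines a finite separable map $C\to\A^1$ whose degree is prime to $|G(k)|$. By Lemma \ref{1.1}, the pullback of a saturated $G$-torsor on $\A^1$ is saturated.
\end{proof}

\end{document}
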